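\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\title[Uniqueness of Tian-Yau metrics]{Uniqueness of Tian-Yau metrics without prescribed asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\del}}
\newcommand{\ddb}{\sqrt{-1}\del\dbar}
\newcommand{\dtt}{\sqrt{-1}\del t\wedge\dbar t}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\re}{{\rm Re}\,}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
Let $D=\{s=0\}$ be a smooth anti-canonical divisor in a Fano manifold $Y$ of dimension $n\geq 2$. We show that the Tian-Yau metric is, up to scale, the only complete, exact, Ricci-flat K\"ahler metric on $Y\setminus D$ whose mass grows at most like a power of $t=-\log|s|^2$. Growth as fast as $\exp(t^{\gamma})$ is allowed, for some $\gamma=\gamma(n)>0$. We prescribe no model at infinity, and we assume nothing about the curvature or the volume form, and no lower bound for the metric or its potential. For $n\geq 3$ we classify the metrics with this growth in all cohomology classes. This answers the uniqueness question of Tian-Yau for such metrics. As an application, biholomorphisms of slow growth between such complements extend to the compactifications.
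\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of complete Calabi-Yau metrics. Let $Y$ be a Fano manifold of dimension $n\geq 2$, let $D=\{s=0\}$ be a smooth anti-canonical divisor, and put $X=Y\setminus D$. Fix a positively curved hermitian metric on $-K_Y$ and write
\[
t=-\log|s|^2\geq 1,\qquad \rho=t^{1+\frac1n}.
\]
Tian-Yau \cite[Theorem 4.2]{TY} constructed a complete, exact, Ricci-flat K\"ahler metric $\omega_{TY}$ on $X$. It is uniformly equivalent to $\ddb\rho$ outside a compact set (see also \cite{Hein}), and we say that a K\"ahler metric with this property is of {\em Calabi type}. The following question goes back to the same paper.

\begin{ques}[Tian-Yau]\label{ques}
To what extent is a complete Ricci-flat K\"ahler metric on $X$ unique?
\end{ques}

On a compact manifold the cohomology class determines the metric, by Calabi's integration by parts. On a complete manifold this can fail even when the volume form is fixed, as the flat and Taub-NUT metrics on $\mathbb{C}^2$ show. For this reason uniqueness theorems usually compare two metrics with the same geometry at infinity. Examples are the theorems of Conlon-Hein \cite{CH} and Benabida \cite{Ben} for asymptotically conical metrics, of Sz\'ekelyhidi \cite{Sz} on $\mathbb{C}^n$, and of Collins-Jacob-Lin \cite{CJL} for asymptotically semi-flat metrics.

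The known answers to Question~\ref{ques} in arbitrary dimension are also of this kind. Hein-Sun-Viaclovsky-Zhang \cite[Theorem 1.2]{HSVZ} proved uniqueness among metrics converging exponentially fast to the Calabi ansatz. Wang \cite{Wang} proved the uniqueness of bounded solutions of the Monge-Amp\`ere equation under sub-quadratic volume growth. The closest result to ours is due to Y. Chen. Let $H^2_+(X)$ be the set of classes $\mathfrak{k}\in H^2(X,\mathbb{R})$ such that $\int_Z\mathfrak{k}^p>0$ for all compact analytic $Z\subset X$ of pure dimension $p>0$. When $Y$ is Fano this is all of $H^2(X,\mathbb{R})$.

\begin{thm}[Theorems 1.3 and 1.5, \cite{Chen}]\label{thm: Chen}
Let $Y$ be a projective manifold of dimension $n\geq 3$ and let $D\in|-K_Y|$ be smooth with ample normal bundle. Every class in $H^2_+(X)$ contains a Ricci-flat metric $\omega_0$ of Calabi type, with volume form independent of the class. A cohomologous Calabi-Yau metric $\omega$ equals $\omega_0$ if $|\omega-\omega_0|_{\omega_0}=O(r^{-\kappa})$ for some $\kappa>0$, where $r$ is the distance from a fixed point.
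\end{thm}

Chen also raises the problem of weakening the decay hypothesis. We show that the two metrics need not be close, or even comparable. A weak integral upper bound on $\omega$ is enough.

\begin{defn}\label{defn: growth}
Let $\omega_Y$ be a K\"ahler form on $Y$ and let $0<\gamma<1$. A K\"ahler form $\omega$ on $X$ has {\em $\gamma$-slow growth} if, for some $C>0$ and all $T\geq 1$,
\[
\int_{\{t\leq T\}}\omega\wedge\omega_Y^{n-1}\leq \exp(CT^{\gamma}).
\]
\end{defn}

The definition does not depend on $\omega_Y$ or on the hermitian metric. It holds for every $\gamma$ if $\omega$ is bounded above by $t^N$ times a cylindrical, Poincar\'e or Calabi type metric, for some $N$. Our main result is the following.

\begin{thm}\label{thm: main}
For each $n\geq 2$ there is a $\gamma=\gamma(n)>0$ with the following property. Let $Y$ be a Fano manifold of dimension $n$ and let $D$ be a smooth anti-canonical divisor. Then every complete, exact, Ricci-flat K\"ahler metric of $\gamma$-slow growth on $Y\setminus D$ is a constant multiple of $\omega_{TY}$.
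\end{thm}

Exactness is automatic when $n\geq 3$ and $b_2(Y)=1$, for instance when $D\subset\mathbb{P}^n$ is a hypersurface of degree $n+1$. Theorem~\ref{thm: main} is a special case of a statement covering all cohomology classes, in the generality of \cite{HSVZ, Chen}.

\begin{thm}\label{thm: general}
Let $Y$ be a projective manifold of dimension $n\geq 2$, let $D\in|-K_Y|$ be smooth with ample normal bundle, and let $\Omega=s^{-1}$. Let $\omega$ be a complete Ricci-flat K\"ahler metric of $\gamma(n)$-slow growth on $X=Y\setminus D$. Then:
\begin{itemize}
\item[$(i)$] $\omega^n=\lambda(\sqrt{-1})^{n^2}\Omega\wedge\overline{\Omega}$ for a constant $\lambda>0$.
\item[$(ii)$] If $\omega_0$ is a metric of Calabi type with $[\omega_0]=[\omega]\in H^2(X,\mathbb{R})$ and $\omega_0^n=\omega^n$, then $\omega=\omega_0$.
\item[$(iii)$] If $n\geq 3$, then $\omega\mapsto([\omega],\lambda)$ is a bijection from the set of all such metrics $\omega$ onto $H^2_+(X)\times\mathbb{R}_{>0}$.
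\end{itemize}
\end{thm}

\begin{rk}
Completeness cannot be dropped; see Remark~\ref{rk: incomplete}. Stretched exponential growth also appears in the linearized problem: Sun-Zhang \cite{SZ} proved that a harmonic function on $(X,\omega_{TY})$ is constant if it is $O(\exp(\epsilon t^{1/2}))$ for small $\epsilon$. Our $\gamma(n)$ is not optimized. We do not treat metrics of faster growth, such as those whose mass grows like a power of $|s|^{-1}$.
\end{rk}

Let us describe the proof. We write $\omega=\omega_0+\ddb v$, where $v$ is bounded above by $\exp(Ct^\gamma)$. The negative part $v^-$ is subharmonic for $\omega$, and we would like to apply an $L^1$ Liouville theorem to it. The difficulty is that the hypothesis concerns the sets $\{t\leq T\}$, whereas the Liouville theorem concerns geodesic balls of the unknown metric. A priori these balls may reach very far towards $D$ along thin sets on which $v$ is very negative. The main step is to exclude this. By Skoda's inequality a plurisubharmonic potential of $\omega$ is comparable to its supremum on $\{t={\rm const.}\}$ outside a set of very small volume. Comparison geometry for $\omega$ shows that such a set cannot influence the growth of subharmonic functions. It follows that a ball of radius $R$ lies in $\{\rho\leq CR^2\}$, just as it does for the Tian-Yau metric.

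Section~\ref{sec: slow} determines the volume form and proves a $\ddb$-lemma for metrics of slow growth. Section~\ref{sec: balls} contains the estimate for geodesic balls. In Section~\ref{sec: unique} we prove the theorems above and give an application to biholomorphisms.

\section{K\"ahler metrics of slow growth}\label{sec: slow}

The purpose of this section is to reduce Theorem~\ref{thm: general} to a statement about a scalar potential. From now on $(Y,D)$ is as in that theorem. Then $-K_Y$ is nef and big, and $D$ is connected by the Hodge index theorem. Moreover $-K_Y$ is semi-ample, and it has a hermitian metric whose curvature $\theta$ is non-negative on $Y$ and positive near $D$ \cite[Section 2]{HSVZ}. We use this metric to define $t\geq 1$ and $\rho$, so that $\ddb t=\theta$ on $X$. Set
\[
\mu=(\sqrt{-1})^{n^2}\Omega\wedge\overline{\Omega},\qquad A_k=\{k\leq t\leq k+1\}.
\]
We write $f^{\pm}=\max(\pm f,0)$. The letters $C,c$ denote positive constants which may depend on the manifold, metrics and potentials under discussion, but not on levels or radii.

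\subsection{Coordinates near the divisor}

Cover $D$ by finitely many charts $(w,z)\in\mathbb{C}\times\mathbb{C}^{n-1}$ in which $D=\{w=0\}$, and put $\zeta=-\log w$. The function $t-2\re\zeta$ is smooth across $D$. Therefore, near $D$ and in the coordinates $(\zeta,z)$, the form
\[
\omega_{cyl}=\theta+\dtt
\]
is uniformly equivalent to the Euclidean metric, and $\mu$ is uniformly equivalent to Lebesgue measure. In particular $\mu(\{t\leq T\})\leq CT$. For large $k$ the shell $A_k$ is connected. It is covered by a bounded number of coordinate balls $W$ of a fixed radius, centered on $A_k$, with $7W\subset\{k-1<t<k+2\}$.

We will need a uniform version of Skoda's inequality on these shells. Inequalities of this kind are used by Y. Li \cite{YLi} in the study of Calabi-Yau degenerations.

\begin{lem}\label{lem: Skoda}
There are $\alpha,C>0$ such that the following holds for all large $k$. If $f\leq 0$ is smooth and plurisubharmonic on $\{k-1<t<k+2\}$ and $\sup_{A_k}f\geq -1$, then $\int_{A_k}e^{-\alpha f}d\mu\leq C$.
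\end{lem}
\begin{proof}
Let $W$ be one of the balls above, and suppose $f(x)\geq -L$ for some $x\in W$ and $L\geq 1$. Applying \cite[Theorem 4.4.5]{Hor} to $(f-f(x))/L$ on a ball centered at $x$ gives $\int_{2W}e^{-f/L}d\mu\leq C$. If another ball $W'$ of the cover meets $W$, then $\mu(W'\cap 2W)\geq c$, and so $f\geq -CL$ at some point of $W'$. We start with $L=1$ and reach every ball of the cover in a bounded number of steps.
\end{proof}

\subsection{The volume form}

\begin{lem}\label{lem: mass}
If $\omega$ has $\gamma$-slow growth, then for large $k$
\begin{equation}\label{eq: cylmass}
\int_{A_k}\omega\wedge\omega_{cyl}^{n-1}\leq\exp(Ck^\gamma).
\end{equation}
If $\omega$ is also Ricci-flat, then $\omega^n$ is a constant multiple of $\mu$.
\end{lem}
\begin{proof}
Choose a smooth convex function $G$ with $G''\geq 1$ on $[k,k+1]$, $G=0$ on $[k+2,\infty)$ and $|G'|\leq 3$. By Stokes' theorem $\int_X\ddb G(t)\wedge\omega\wedge\theta^{n-2}=0$. Hence
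\[
\int_{A_k}\dtt\wedge\omega\wedge\theta^{n-2}\leq 3\int_{\{t\leq k+2\}}\omega\wedge\theta^{n-1},
\]
and \eqref{eq: cylmass} follows on expanding $\omega_{cyl}^{n-1}$.

If $\omega$ is Ricci-flat, then $\omega^n=e^h\mu$ with $h$ pluriharmonic. Near $D$ the arithmetic-geometric mean inequality gives $e^{h/n}\leq C\,{\rm Tr}_{\omega_{cyl}}\omega$. By \eqref{eq: cylmass} and the sub-mean value inequality for $e^{h/n}$, we get $h\leq Ct^\gamma$. For $\epsilon>0$, apply the maximum principle to $h+\epsilon\log|w|$ on the punctured discs $\{z={\rm const.}\}$, and let $\epsilon\to0$. This shows that $h$ is bounded above. So $h$ extends to a plurisubharmonic function on $Y$, and is constant.
\end{proof}

\subsection{The $\ddb$-lemma}

As in \cite[Section 4]{CJL}, we obtain the potential from the $\ddb$-lemma on the compactification. Our forms have infinite mass near $D$, so we first remove their singular part.

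\begin{prop}\label{prop: ddb}
Suppose that $\omega$ has $\gamma$-slow growth, that $\omega_0$ is of Calabi type, and that $\omega-\omega_0$ is exact. Then $\omega=\omega_0+\ddb v$ for a smooth function $v$ with $v\leq\exp(Ct^\gamma)$.
\end{prop}
\begin{proof}
Let $\eta=\omega-\omega_0$. In this proof $m_k$ denotes a quantity of the form $\exp(Ck^\gamma)$.

We first work in one chart, with $z$ in the unit ball. The domain $P_k=\{k<\re\zeta<k+4,\ |z|<1\}$ is Stein and $H^2(P_k,\mathbb{R})=0$. Thus every closed real $(1,1)$-form in $L^1(P_k)$ has a potential in $L^1_{loc}(P_k)$. By the open mapping theorem, the potential can be chosen so that its $L^1$ norm on a given compact subset is bounded by a constant times the norm of the form. The $P_k$ are translates of one another, and $\|\eta\|_{L^1(P_k)}\leq m_k$ by \eqref{eq: cylmass}. So for $k\geq k_1$ there are smooth functions $f_k$ on $P_k$ with $\ddb f_k=\eta$, whose $L^1$ norms on
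\[
\{k+\tfrac12\leq\re\zeta\leq k+\tfrac72,\ |z|\leq\tfrac12\}
\]
are at most $m_k$.

The pluriharmonic function $f_{k+1}-f_k$ can be written as $c_k(\re\zeta-k)+\re H_k$, with $c_k\in\mathbb{R}$ and $H_k$ holomorphic. Split the Laurent series in $w$ as $H_k=H_k'+H_k''$, where $H_k''$ contains the negative powers. Put $h_k'=c_k(\re\zeta-k)+\re H_k'$ and $h_k''=\re H_k''$. For $|z|\leq\frac13$, interior estimates and Cauchy's inequalities give
\[
\begin{aligned}
|h_k'|&\leq m_k(\re\zeta-k) &&\text{ on }\{\re\zeta\geq k+2\},\\
|h_k''|&\leq m_ke^{\re\zeta-k} &&\text{ on }\{\re\zeta\leq k+3\}.
\end{aligned}
\]
On $\{k+1\leq\re\zeta\leq k+3,\ |z|\leq\frac13\}$ define
\[
f=f_k-\sum_{k_1\leq j<k}h_j'+\sum_{j\geq k}h_j''.
\]
The series converges because $\gamma<1$, and the definitions for $k$ and $k+1$ agree on the overlap. Hence $\ddb f=\eta$, and the $L^1$ norm of $f$ on the $k$-th strip is at most $m_k$.

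We obtain in this way finitely many open sets $U_i\subset Y$ covering $D$, and a potential $f^{(i)}$ for $\eta$ on each $U_i\setminus D$. Write $\eta=d\beta$ on $X$, and normalize $d^c$ by $dd^c=\ddb$. After adding a multiple of $\log|w|$ to $f^{(i)}$, we may assume that the closed form $d^cf^{(i)}-\beta$ has zero period around $D$. Then $d^c(f^{(i)}-f^{(j)})$ has zero period as well. So near a point of $D\cap U_i\cap U_j$, the difference $f^{(i)}-f^{(j)}$ is the real part of a holomorphic function on the complement of $D$. It is $O(\exp(Ct^\gamma))=o(|w|^{-1})$, so the Laurent series has no negative powers. Thus $f^{(i)}-f^{(j)}$ extends smoothly across $D$.

Choose $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ near $D$, and put $v_1=\sum\chi_if^{(i)}$. Then $\eta-\ddb v_1$ extends to a smooth closed $(1,1)$-form on $Y$ which is exact on $X$. The kernel of $H^2(Y,\mathbb{R})\to H^2(X,\mathbb{R})$ is spanned by $[\theta]$, so this form equals $\kappa\theta+\ddb v_2$ with $\kappa\in\mathbb{R}$ and $v_2\in C^\infty(Y)$. Now $v=v_1+v_2+\kappa t$ satisfies $\ddb v=\eta$ and $\int_{A_k}|v|\,d\mu\leq m_k$. Since $v+C\rho$ is plurisubharmonic near $D$ for large $C$, the upper bound follows from the sub-mean value inequality.
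\end{proof}

\section{The size of geodesic balls}\label{sec: balls}

In this section $\omega_0$ is a Ricci-flat metric of Calabi type, and $\omega=\omega_0+\ddb v$ is a complete K\"ahler metric with
\begin{equation}\label{eq: setup}
\omega^n=\omega_0^n,\qquad v\leq\exp(Ct^\gamma),\qquad \sup_Xv>0.
\end{equation}
By Lemma~\ref{lem: mass} the Riemannian measures of both metrics are constant multiples of $\mu$. Write $\Delta={\rm Tr}_\omega\ddb$ and $\Delta_0={\rm Tr}_{\omega_0}\ddb$. The arithmetic-geometric mean inequality gives
\begin{equation}\label{eq: AMGM}
\Delta_0v={\rm Tr}_{\omega_0}\omega-n\geq0,\qquad \Delta v=n-{\rm Tr}_\omega\omega_0\leq 0.
\end{equation}
Balls and distances refer to $\omega$ unless we say otherwise. Fix $p\in X$ and set
\[
B_R=B(p,R),\qquad \tau(R)=\sup_{B_R}t,\qquad V(T)=\sup_{\{t\leq T\}}v.
\]
Fix a large integer $k_0$ with $V(k_0)>0$, and constants $0<c_0\leq C_0$ such that
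\[
c_0\ddb\rho\leq\omega_0\ \text{ on }X,\qquad \omega_0\leq C_0\ddb\rho\ \text{ on }\{t>k_0-1\}.
\]
The function $\phi=v+C_0\rho$ is plurisubharmonic on $\{t>k_0-1\}$. By \eqref{eq: AMGM} the supremum $V(T)$ is attained on $\{t=T\}$. Thus, for $T\geq k_0$,
\[
M(T):=V(T)+C_0T^{1+\frac1n}=\sup_{\{t\leq T\}}\phi=\sup_{\{t=T\}}\phi .
\]
We put $\Lambda_k=M(k+2)-M(k)>0$. The goal of the section is the following estimate.

\begin{thm}\label{thm: balls}
There is a $\gamma=\gamma(n)>0$ such that \eqref{eq: setup} implies
\[
\tau(R)\leq CR^{\frac{2n}{n+1}},\qquad M(T)\leq CT^2,\qquad \Lambda_k\leq Ck
\]
for all $R\geq1$ and $T,k\geq k_0$.
\end{thm}

\subsection{Subharmonic functions}

We begin with some consequences of the fact that $(X,\omega)$ is complete and non-compact with non-negative Ricci curvature. By \cite{Yau} and the Bishop-Gromov inequality,
\begin{equation}\label{eq: vol}
\Vol\,B(x,r)\geq c\,(r/R)^{2n}R\qquad\text{ for } R\geq1,\ x\in B_{2R},\ 0<r\leq R.
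\end{equation}
By Laplacian comparison, the distance $d$ from any point satisfies
\begin{equation}\label{eq: barrier}
\Delta d^{-2n}\geq c\,d^{-2n-2}
\end{equation}
in the sense of distributions on $\{d>0\}$. Taking this point at distance $2r$ from $x$, we find on any ball $B(x,r)$ a Lipschitz function $q$ with
\begin{equation}\label{eq: q}
\Delta q\geq n,\qquad 0\leq q\leq Cr^2.
\end{equation}

\begin{lem}\label{lem: Ric}
There is a constant $b=b(n)>0$ such that the following hold.
\begin{itemize}
\item[$(i)$] If $f\geq0$ is locally Lipschitz and $\Delta f\geq-n$, then
\[
f(x)\leq Cr^2+\frac{C}{\Vol\,B(x,r)}\int_{B(x,r)}f\,d\mu .
\]
\item[$(ii)$] Let $u$ be smooth with $\Delta u\leq n$, and let $\psi>0$ be continuous and subharmonic. If $0<r\leq R$, $E\geq 0$ and $\psi\leq u+E$ on $B_{R+r}$, then
\[
\sup_{B_R}\psi\leq C(R/r)^b\left(E+R^2+|u(p)|\right).
\]
\item[$(iii)$] If $1<R<R'$, then $\tau(R')-\tau(R)\geq (R'-R)(R')^{-2n-1}(\tau(R')-\tau(1))$.
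\end{itemize}
\end{lem}
\begin{proof}
Part $(i)$ is the Li-Schoen mean value inequality \cite{LS} for the non-negative subharmonic function $f+q$.

For $(ii)$, choose a smoothly bounded open set $U$ with $B_{R+r/2}\subset U\Subset B_{R+r}$. Let $h$ be the harmonic function on $U$ which equals $\psi$ on $\del U$. With $q$ as in \eqref{eq: q} for the ball $B_{2R}$, the maximum principle gives
\[
0<\psi\leq h\leq u+E+CR^2-q\quad\text{ on }U.
\]
In particular $h(p)\leq |u(p)|+E+CR^2$. By the Cheng-Yau estimate \cite{CY}, $|\nabla\log h|\leq b/(R+r/2-d(p,\cdot))$ on $B_R$. Integrating along minimal geodesics from $p$ gives $h\leq(3R/r)^bh(p)$ on $B_R$.

For $(iii)$, let $d=d(p,\cdot)$. Since $t$ is subharmonic, \eqref{eq: barrier} and the maximum principle give
\[
t\leq\tau(R')-(\tau(R')-\tau(1))\frac{d^{-2n}-(R')^{-2n}}{1-(R')^{-2n}}\quad\text{ on }\{1\leq d\leq R'\}.
\]
Hence $\tau(R')-\tau(R)\geq(R^{-2n}-(R')^{-2n})(\tau(R')-\tau(1))$, which implies the claim.
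\end{proof}

\subsection{The potential on the shells}

We first replace $M$ by a convex function.

\begin{lem}\label{lem: convex}
If $k_0$ is large, there are a constant $a>0$ and a convex non-decreasing function $N:\mathbb{R}\to(0,\infty)$ with
\[
N(T-a)\leq M(T)\leq N(T+a)\qquad\text{ for }T\geq k_0.
\]
\end{lem}
\begin{proof}
For a suitable $m$, choose $s_1,\dots,s_n\in H^0(Y,-mK_Y)$ with no common zero on $D$. Let $F=(s_1/s^m,\dots,s_n/s^m):X\to\mathbb{C}^n$ and $\hat t=\frac1m\log|F|^2$. There is an $a$ with $\hat t\leq t+a$ on $X$ and $\hat t\geq t-a$ near $D$. Fix $T_*$ so that $\theta>0$ on $\{\hat t\geq T_*\}$. We may assume that $\{\hat t\leq T_*\}\subset\{t\leq k_0\}$ and that $\hat t\geq t-a$ on $\{t\geq k_0\}$.

The function $\hat\phi=\max(\phi,M(k_0))$ is plurisubharmonic on $X$. Let $N(T)$ be its supremum on $\{\hat t\leq\max(T,T_*)\}$. The stated inequalities are then clear, and we only need convexity on $[T_*,\infty)$. Let $T_*\leq T_1<T_2$, and let $L$ be the affine function which agrees with $N$ at $T_1$ and $T_2$. For a line $\ell\subset\mathbb{C}^n$ through the origin, consider the relatively compact analytic set $F^{-1}(\ell)\cap\{T_1<\hat t<T_2\}$. Its components have positive dimension, and none is compact because $t$ is strictly plurisubharmonic there. The function $\hat t$ is pluriharmonic on it, so $\hat\phi\leq L(\hat t)$ by the maximum principle. As $\ell$ is arbitrary, $N\leq L$ on $[T_1,T_2]$.
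\end{proof}

Writing $N'$ for the right derivative, we deduce that
\begin{equation}\label{eq: Lambda}
\Lambda_k\leq CN'(k+a+2).
\end{equation}
Next, apply Lemma~\ref{lem: Skoda} to $(\phi-M(k+2))/\Lambda_k$. For $k\geq k_0$ and $y\geq0$ this gives
\begin{equation}\label{eq: tail}
\begin{aligned}
\mu\left(A_k\cap\{\phi<M(k+2)-y\}\right)&\leq Ce^{-\alpha y/\Lambda_k},\\
\int_{A_k}(M(k+2)-y-\phi)^+\,d\mu&\leq C\Lambda_ke^{-\alpha y/\Lambda_k}.
\end{aligned}
\end{equation}

Let $\epsilon=c_0/(2C_0)\leq\frac12$ and define
\[
u=v+c_0\rho,\qquad \psi=\epsilon N(t-a),\qquad g=(\psi-u)^+.
\]
Then $\Delta u=n-{\rm Tr}_\omega(\omega_0-c_0\ddb\rho)\leq n$, and $\psi$ is plurisubharmonic. Hence $\Delta g\geq-n$. The point of the construction is that $g$ vanishes outside a set of small volume.

\begin{lem}\label{lem: sparse}
For $T\geq k_0$ we have
\[
\mu(\{g>0\}\cap\{t\leq T\})\leq CT^\gamma,\qquad \int_{\{t\leq T\}}g\,d\mu\leq CT^\gamma\left(1+N'(T+a+2)\right).
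\]
\end{lem}
\begin{proof}
On $\{t\geq k_0\}$ we have $\psi\leq\epsilon M(t)$ and $V(t)>0$. Therefore
\[
u-\psi\geq\phi-M(t)+V(t)+c_0\rho-\epsilon M(t)\geq\phi-M(t)+\epsilon M(t).
\]
So $g\leq(M(k+2)-\epsilon M(k)-\phi)^+$ on $A_k$, and we can use \eqref{eq: tail} with $y=\epsilon M(k)$. For fixed $c>0$ there is a $C$ with
\begin{equation}\label{eq: elem}
e^{-c/x}\leq C\log(1+x)\qquad\text{ for all }x>0.
\end{equation}
Together with \eqref{eq: setup}, this gives
\[
\sum_{k_0\leq k\leq T}e^{-\alpha\epsilon M(k)/\Lambda_k}\leq C\sum_{k_0\leq k\leq T}\log\frac{M(k+2)}{M(k)}\leq C\log\frac{M(T+2)}{M(k_0)}\leq CT^\gamma .
\]
Both estimates follow, using \eqref{eq: Lambda} for the second.
\end{proof}

\subsection{Proof of the estimate}

With $b$ as in Lemma~\ref{lem: Ric}, we fix
\[
\delta=\frac{1}{2(3b+8n+4)},\qquad \gamma=\gamma(n)=\frac{\delta}{8n}.
\]
Set $E(R)=\sup_{B_R}g$ and $\Psi(R)=\sup_{B_R}\psi=\epsilon N(\tau(R)-a)$. For large $R$, Lemma~\ref{lem: convex} gives
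\begin{equation}\label{eq: Psi}
c\,\tau(R)^{1+\frac1n}\leq\epsilon M(\tau(R)-2a)\leq\Psi(R)\leq \epsilon M(\tau(R)).
\end{equation}
We first prove a crude polynomial bound.

\begin{prop}\label{prop: poly}
For all large $R'$ we have $\tau(R')\leq(R'+1)^{1/\delta}$.
\end{prop}
\begin{proof}
We select a radius by Borel's classical argument. We claim that there is an $R\in[R',R'+1]$ such that
\begin{equation}\label{eq: Borel}
\tau(R+K^{-\delta})\leq2K,\qquad\text{ where }K=\tau(R).
\end{equation}
If not, start from $R'$ and repeatedly replace $R$ by $R+\tau(R)^{-\delta}$. At each step $\tau$ at least doubles, so the steps have total length at most $\tau(R')^{-\delta}/(1-2^{-\delta})\leq1$. Then $\tau(R'+1)=\infty$, which is impossible since $\omega$ is complete.

It suffices to show that $K\leq R^{1/\delta}$. Suppose instead that $R<K^\delta$. Let
\[
m=\lceil K^\delta\rceil,\qquad r=\frac{K^{-\delta}}{3m}\geq\frac{K^{-2\delta}}{6},\qquad R_i=R+3ir\quad(0\leq i\leq m).
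\]
Then $R_m\leq 2K^\delta$, and $K\leq\tau\leq2K$ on $[R_0,R_m]$ by \eqref{eq: Borel}. Fix $i<m$ and put $T=\tau(R_i+2r)$. Lemma~\ref{lem: Ric}$(iii)$ gives
\[
\tau(R_{i+1})-T\geq cK^{1-(2n+3)\delta},
\]
which is much larger than $a$. Since $N$ is convex and positive,
\[
N'(T+a+2)\leq\frac{N(\tau(R_{i+1})-a)}{\tau(R_{i+1})-T-2a-2}\leq CK^{(2n+3)\delta-1}\Psi(R_{i+1}).
\]
For $x\in B_{R_i+r}$ the ball $B(x,r)$ lies in $\{t\leq T\}$, and by \eqref{eq: vol} its volume is at least $cK^{-6n\delta}$. Lemma~\ref{lem: Ric}$(i)$ and Lemma~\ref{lem: sparse} now yield
\[
E(R_i+r)\leq CK^{(8n+4)\delta}\left(1+K^{-1}\Psi(R_{i+1})\right).
\]
We insert this in Lemma~\ref{lem: Ric}$(ii)$, noting that $R_i/r\leq CK^{3\delta}$. Since $\Psi(R_{i+1})\geq cK$ by \eqref{eq: Psi}, we obtain
\[
\Psi(R_i)\leq CK^{(3b+8n+4)\delta}\left(1+K^{-1}\Psi(R_{i+1})\right)\leq CK^{-1/2}\,\Psi(R_{i+1}).
\]
When $R'$ is large, so is $K$, and hence $\Psi(R_{i+1})\geq2\Psi(R_i)$ for every $i<m$. It follows that
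\[
2^{K^\delta}\Psi(R)\leq\Psi(R_m)\leq M(2K)\leq\exp(CK^\gamma).
\]
As $\gamma<\delta$ and $\Psi(R)\geq 1$, this is false for large $K$.
\end{proof}

Proposition~\ref{prop: poly} shows that $\{g>0\}$ occupies a tiny proportion of every large geodesic ball. We can therefore iterate the mean value inequality, in the manner of Landis' growth lemma \cite{Landis}.

\begin{proof}[Proof of Theorem~\ref{thm: balls}]
Let $R$ be large. By Proposition~\ref{prop: poly} we have $\tau(3R)^\gamma\leq CR^{1/(8n)}$. Since $N'(T)\leq N(T+1)\leq\exp(CT^\gamma)$, Lemma~\ref{lem: sparse} gives
\[
\mu(\{g>0\}\cap B_{3R})\leq CR^{\frac1{8n}},\qquad\int_{B_{3R}}g\,d\mu\leq\exp(CR^{\frac1{8n}}).
\]
The second bound and Lemma~\ref{lem: Ric}$(i)$ imply that $E(2R)\leq\exp(CR^{1/(8n)})$.

Now take $r=R^{1-\frac1{4n}}$. By \eqref{eq: vol}, balls of radius $r$ centered in $B_{2R}$ have volume at least $cR^{1/2}$. So for $R\leq R'\leq 2R-r$, Lemma~\ref{lem: Ric}$(i)$ gives
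\[
E(R')\leq CR^2+CR^{\frac1{8n}-\frac12}E(R'+r)\leq CR^2+\tfrac12E(R'+r).
\]
We iterate this $j=\lfloor R^{1/(4n)}\rfloor$ times and find
\[
E(R)\leq CR^2+2^{-j}E(2R)\leq CR^2 .
\]
Applying this bound at radius $2R$, and then Lemma~\ref{lem: Ric}$(ii)$ with $r=R$, we get $\Psi(R)\leq CR^2$.

By \eqref{eq: Psi} this proves the bound for $\tau$, and also that $M(\tau(R)-2a)\leq CR^2$. On the other hand $cR\leq\Vol\,B_R\leq C\tau(R)$ by \eqref{eq: vol}. Hence $M(T)\leq CT^2$. Finally $N'(T)\leq N(2T)/T\leq CT$, and so $\Lambda_k\leq Ck$ by \eqref{eq: Lambda}.
\end{proof}

\section{Uniqueness and applications}\label{sec: unique}

By Theorem~\ref{thm: balls}, the ball $B_R$ lies in a set $\{t\leq T\}$ with $T^{1+1/n}$ comparable to $R^2$. It remains to show that $v^-$ is small on this scale.

\begin{prop}\label{prop: neg}
Assume \eqref{eq: setup}, with $\gamma=\gamma(n)$. Then
\[
\liminf_{T\to\infty}\ T^{-1-\frac1n}\int_{\{t\leq T\}}v^-\,d\mu=0.
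\]
\end{prop}
\begin{proof}
Suppose first that $V(T)\geq T^{\frac1n+\frac14}$ for all large $T$. On $A_k$ we have
\[
-v=C_0\rho-\phi\leq M(k+2)-V(k)-\phi .
\]
So \eqref{eq: tail} and Theorem~\ref{thm: balls} give $\int_{A_k}v^-d\mu\leq Ck\,e^{-\alpha V(k)/\Lambda_k}$. Moreover
\[
\Lambda_k\leq2\max\{V(k+2)-V(k),\,Ck^{1/n}\}.
\]
Using \eqref{eq: elem}, we deduce that
\[
e^{-\alpha V(k)/\Lambda_k}\leq C\log\frac{V(k+2)}{V(k)}+\exp(-ck^{1/4}).
\]
We sum over $k$ and use $V(T)\leq CT^2$. This gives $\int_{\{t\leq T\}}v^-d\mu\leq CT\log T$, which suffices.

Otherwise $V(2T)\leq(2T)^{\frac1n+\frac14}$ along a sequence $T\to\infty$. In this case it is enough to prove that
\begin{equation}\label{eq: bands}
\int_{\{t\leq T\}}v^-\,d\mu\leq C+C\,T^{1/2}\,V(2T).
\end{equation}
For this we use the geometry of $\omega_0$. Let $j$ be a large integer. On $\{j^2/2\leq t\leq2j^2\}$ the metric $\omega_0$ is uniformly equivalent to
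\[
j^{2/n}\left(\theta+j^{-2}\dtt\right).
\]
Hence the band $S_j=\{j^2\leq t\leq(j+1)^2\}$ has $\omega_0$-diameter less than $r_j=Cj^{1/n}$, and $|dt|_{\omega_0}\leq Cj^{1-1/n}$ on this region. Choose $x_j\in\{t=j^2\}$ with $v(x_j)=V(j^2)$. There is an integer $l$, independent of $j$, such that
\[
S_j\subset B_{\omega_0}(x_j,r_j)\subset B_{\omega_0}(x_j,2r_j)\subset\{(j-l)^2\leq t\leq(j+l)^2\}.
\]
The last set has volume at most $Cj$. On it the function $f_j=V((j+l)^2)-v$ satisfies $f_j\geq v^-\geq 0$, and $\Delta_0f_j\leq0$ by \eqref{eq: AMGM}.

The metric $\omega_0$ is complete and Ricci-flat, so the weak Harnack inequality holds \cite{SC}: the mean over $B_{\omega_0}(x,r)$ of a non-negative superharmonic function on $B_{\omega_0}(x,2r)$ is at most $C(n)$ times its value at $x$. Therefore
\[
\int_{S_j}v^-\,d\mu\leq Cj\,f_j(x_j)=Cj\left(V((j+l)^2)-V(j^2)\right).
\]
Summing over $j\leq T^{1/2}$ proves \eqref{eq: bands}.
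\end{proof}

We can now prove the results stated in the introduction. The last step is a standard $L^1$ Liouville argument; compare \cite{PLi}.

\begin{proof}[Proof of Theorems~\ref{thm: main} and~\ref{thm: general}]
Part $(i)$ of Theorem~\ref{thm: general} is Lemma~\ref{lem: mass}. For $(ii)$, write $\omega=\omega_0+\ddb v$ as in Proposition~\ref{prop: ddb}, and suppose that $v$ is not constant. After adding a constant we may assume that $v$ takes both signs. Then \eqref{eq: setup} holds, and $v^-$ is a non-constant, non-negative function with $\Delta v^-\geq0$. By Theorem~\ref{thm: balls} and Proposition~\ref{prop: neg} there are radii $R_j\to\infty$ with
\[
R_j^{-2}\int_{B_{R_j}}v^-\,d\mu\longrightarrow0.
\]
By \cite[Theorem 6.33]{CC} there are cut-off functions $0\leq\chi_j\leq 1$, supported in $B_{R_j}$ and equal to $1$ on $B_{R_j/2}$, with $|\Delta\chi_j|\leq CR_j^{-2}$. The measure $\Delta v^-$ thus satisfies
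\[
\int_{B_{R_j/2}}\Delta v^-\leq\int_Xv^-\,\Delta\chi_j\,d\mu\longrightarrow0 .
\]
So $v^-$ is harmonic and non-negative, and hence constant by \cite{CY}. This contradiction proves $(ii)$.

If $n\geq3$, then Theorem~\ref{thm: Chen} and scaling provide a Ricci-flat metric of Calabi type for each pair in $H^2_+(X)\times\mathbb{R}_{>0}$. Such metrics are complete and of slow growth, so $(iii)$ follows from $(i)$ and $(ii)$. For Theorem~\ref{thm: main}, apply $(ii)$ to the multiple of $\omega_{TY}$ which has the same volume form as $\omega$.
\end{proof}

\begin{rk}\label{rk: incomplete}
Theorem~\ref{thm: main} is false for incomplete metrics. Take $Y=\mathbb{P}^n$ and a smooth $D'\in|-K_Y|$ transverse to $D$. Let $\tilde Y$ be the blow-up of $Y$ along $D\cap D'$, and let $\tilde D$ be the strict transform of $D$. Any K\"ahler class of $\tilde Y$ contains an asymptotically cylindrical Ricci-flat metric on $\tilde Y\setminus\tilde D$ \cite{TY, HHN}. Its restriction to $X$ is exact and Ricci-flat, and its mass on $\{t\leq T\}$ is $O(T)$. It is incomplete, so it is not a multiple of $\omega_{TY}$.
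\end{rk}

\subsection{Applications}

A complete metric can be pulled back by a biholomorphism about which very little is known. Since Theorem~\ref{thm: main} requires only an upper bound, it gives the following algebraicity statement.

\begin{cor}
Let $(Y,D)$ and $(Y',D')$ be Fano manifolds of dimension $n\geq2$ with smooth anti-canonical divisors, and let $t,t'$ be the corresponding functions on their complements $X,X'$. Let $F:X\to X'$ be a biholomorphism with $t'\circ F\leq\exp(Ct^{\gamma(n)})$. Then $F$ extends to an isomorphism $(Y,D)\to(Y',D')$.
\end{cor}
\begin{proof}
Here we may take $\theta$ and $\theta'$ to be K\"ahler forms. The metric $F^*\omega'_{TY}$ is complete, exact and Ricci-flat, and it is bounded above by $C\ddb(\rho'\circ F)$. Integrating by parts against a cut-off function of $t$ gives
\[
\int_{\{t\leq T\}}F^*\omega'_{TY}\wedge\theta^{n-1}\leq C\sup_{\{t\leq T+1\}}\rho'\circ F\leq\exp(CT^{\gamma(n)}).
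\]
By Theorem~\ref{thm: main}, $F$ is a homothety of the Tian-Yau metrics. Far from a fixed point the $\omega_{TY}$-distance to it is comparable to $\rho^{1/2}$, and so $C^{-1}t\leq t'\circ F\leq Ct$. Thus $F$ and $F^{-1}$ preserve regular functions, and $F$ is an algebraic isomorphism.

Since $D$ is irreducible, $F^*\Omega'$ is a constant multiple of $\Omega$. Since $D$ is smooth, ${\rm ord}_D$ is the only divisorial valuation along which $\Omega$ has a pole, and the same is true for $D'$ and $\Omega'$. So $F^*$ preserves the pole order of regular functions. It therefore identifies the graded rings $\bigoplus_mH^0(Y',mD')$ and $\bigoplus_mH^0(Y,mD)$, and the corollary follows on taking ${\rm Proj}$.
\end{proof}

\end{document}
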